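\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathsf{b}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
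\numberwithin{equation}{section}

\title{An invariance principle for unipotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a large class of unipotent flows on $\SL_d(\R)/\Gamma$, we prove that the
ergodic integrals of smooth functions, divided by $\sqrt T$, converge in
distribution to a Brownian motion when $T$ tends to infinity in a set of
logarithmic density one. The initial measure can be any absolutely continuous
one, and the orbit can be conditioned at both ends. For the horocycle flow,
the central limit theorem is known to fail. The proof is based on a rigidity
theorem, which characterizes Gaussian white noise by its invariance under
polynomial shears.
\end{abstract}

\maketitle

Consider an ergodic flow $u_t$ on a probability space, and the integrals
$S_Tf=\int_0^T f\circ u_t\dd t$ of a bounded function. The quantity
$S_Tf/\sqrt T$ hardly changes when the starting point is moved along its
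orbit. For this reason, a limit theorem for it does not depend on the initial
density \cite{Eagleson,Zweimuller}. Gou\"ezel~\cite{Gouezel} has shown that,
in a mixing system, it even survives a conditioning at both times $0$ and $T$.
These results use an asymptotic symmetry to transfer a limit theorem which has
been obtained by other means, usually from hyperbolicity. It is natural to ask
whether asymptotic symmetries can also produce the limit theorem.

Unipotent flows are a natural test for this question. Sinai asked whether they
satisfy the central limit theorem (see the discussion in~\cite{BG}). For the
horocycle flow on a compact surface, Flaminio and Forni~\cite{FF} gave a
negative answer, and Bufetov and Forni~\cite{BF} described the limit
processes. Gaussian limits reappear if the flow is sampled at lacunary
times~\cite{BG}, or if the time rather than the point is random~\cite{DS}.
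Smooth systems of zero entropy with a central limit theorem have also been
constructed, see~\cite{DDKN,Analytic}. In higher rank, a unipotent flow can
have integrable correlations, so that the variance of $S_Tf$ grows linearly.
However, its entropy is zero, which excludes martingale approximations, and
its polynomial rate of mixing controls only finitely many moments. To our
knowledge, no nondegenerate Gaussian limit for $S_Tf/\sqrt T$ was known in
this situation, even along a subsequence.

We prove such a limit theorem, in functional form, along a set of times of
logarithmic density one. It is stated in Section~\ref{sec:flows}, where we
deduce it from a rigidity theorem: the shearing of nearby orbits gives so many
symmetries to the limit processes that they have to be Gaussian. The other
sections prove the rigidity theorem. In Section~\ref{sec:noises}, we extract
from a non-Gaussian process another one with very few deformations. In
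Section~\ref{sec:joinings}, we show that these deformations are polynomial. In
Section~\ref{sec:counting}, we count them in two ways and reach a
contradiction. The rigidity theorem is in the spirit of the theorem of
Foia\c{s} and Str\u{a}til\u{a}~\cite{FS,Parreau}, although its proof is
unrelated. The use of shearing and joinings comes from Ratner~\cite{Ratner},
and the final count is modelled on the comparison of stable and unstable
entropies by Margulis and Tomanov~\cite{MT}.

\section{Unipotent flows}
\label{sec:flows}

Let $\Gamma$ be a lattice in $G=\SL_d(\R)$, and $\mu$ the Haar probability
measure on $G/\Gamma$. Let $\mathcal D$ be the space of real smooth functions
of zero average which are constant outside a compact set. A set $\mathcal
T\subset[1,\infty)$ has logarithmic density one if $\int_{\mathcal
T\cap[1,T]}\dd t/t\sim\log T$.

\begin{thm}
\label{thm:main}
Let $u_t=\exp(tU)$, where $U$ is nilpotent. Assume that the Jordan form of $U$
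contains a block of size at least $22$, and two further blocks of the same
size as each other (possibly of size $1$). There is a set $\mathcal T$ of
logarithmic density one such that, for every $f\in\mathcal D$, the process
$(S_{sT}f/\sqrt T)_{s\in[0,1]}$ on $(G/\Gamma,\mu)$ converges in distribution
in $C[0,1]$, when $T\to\infty$ in $\mathcal T$, to a Brownian motion of
variance
\[
 \sigma^2(f)=\int_\R\int f\cdot f\circ u_t\dd\mu\dd t.
\]
The quadratic form $\sigma^2$ is not identically zero.
\end{thm}

\begin{cor}
Let $\phi_1,\phi_2\in L^2(\mu)$ be nonnegative with integral $1$. The same
convergence holds for the normalizations of the measures
$\phi_1\cdot\phi_2\circ u_T\dd\mu$. It also holds for any probability measure
which is absolutely continuous with respect to $\mu$.
\end{cor}
\begin{proof}
The argument of~\cite[Section~2]{Gouezel} applies along any sequence of times.
We may assume that $\phi_1,\phi_2$ are bounded. Composing the process with
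$u_t$ changes it by $O(\abs t/\sqrt T)$. Hence, the weight can be replaced
with its average under $u_t$ for $t\in[0,k]$. By mixing, this average is close
to $1$ in $L^2$ when $k$ and then $T$ are large.
\end{proof}

To state the rigidity theorem, let $V$ be the space of real polynomials of
degree at most $11$. Let $B$ be the group of maps $(s,y)\mapsto
(\beta(s),y+P(s))$, where $P\in V$ and $\beta$ is affine and increasing. The
words \emph{translation} and \emph{dilation} refer to the variable $s$. The
constant polynomial $y$, which is central in $B$, is denoted by $v_y$. A
\emph{system} is a measure-preserving action on a standard probability space.
We write it on the right, and we set $gF(x)=F(xg)$. We use freely the
existence of point realizations, of compact models and of strictly equivariant
versions, see~\cite[Section~2.1 and Appendix~B]{Zimmer}.

Fix a compact symmetric set $E\subset\R\setminus\{0\}$. For an interval $I$,
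let $\Sigma_I\subset V^*$ be the set of linear forms $P\mapsto\eta P(s)$ with
$\eta\in E$ and $s\in I$.

\begin{definition}
A field on a $V$-system $\Omega$ is a bounded real linear map $Y:L^2(\R)\to
L^2(\Omega)$ such that the spectral measure of $Y(\chi)$ is carried by
$\Sigma_I$ whenever $\chi$ is supported in $I$. A noise on a $B$-system is a
field $n$ such that $\beta n(\chi)=n(\chi\circ\beta^{-1})/\sqrt{\beta'}$ for
every increasing affine map $\beta$.
\end{definition}

\begin{thm}
\label{thm:rigid}
Let $L=\SL_2(\R)$, and let $(\Omega,\nu)$ be a $B\times L$-system. Assume that
$B$ is ergodic, and that every $L$-invariant set is invariant under
translations. Then $n(\chi)$ is Gaussian for every noise $n$ and every
$\chi\in L^2(\R)$.
\end{thm}

The degree matters here. The limit process of quadratic Weyl sums has
analogous symmetries in degree two, and it is not Gaussian~\cite{CM}.

We first explain how Theorem~\ref{thm:main} follows. For functions of zero
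average and $g\in G$,
\begin{equation}
\label{eq:decay}
 \abs*{\int f_1\circ g\cdot f_2\dd\mu}\leq
 C_\epsilon(\norm g\norm{g^{-1}})^{-1/2+\epsilon}\norm{f_1}_{H^1}\norm{f_2}_{H^1}.
\end{equation}
Indeed, as $d\geq3$, the restriction of $L^2_0(\mu)$ to a coordinate copy of
$\SL_2(\R)$ is tempered \cite[Chapter~V]{HT}. Its coefficients between $C^1$
vectors are therefore $O(r^{-1+\epsilon})$ at $\mathrm{diag}(r,r^{-1})$,
see~\cite{CHH}. The diagonal part of the Cartan decomposition of $g$ is the
product of such a matrix, with $r^2=\norm g\norm{g^{-1}}$, and of a matrix
commuting with this $\SL_2(\R)$. This gives~\eqref{eq:decay}.

In particular, the correlations of $u_t$ are $O(\abs t^{-20})$. Let $f$ be a
nonnegative bump function of height $1$ and radius $r$, minus its average. The
times $\abs t\leq1/r$ contribute at least $cr^{\dim G+1}-Cr^{2\dim G-1}$ to
$\sigma^2(f)$, and the other ones contribute $O(r^{\dim G+17})$. Thus
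$\sigma^2(f)>0$ for small $r$.

\begin{lem}
\label{lem:L4}
For $f\in\mathcal D$, one has $\norm{S_Tf}_{L^4}\leq C\sqrt T$ for all $T>0$.
\end{lem}
\begin{proof}
We use the averaging method of~\cite{BEG}. Identify the large Jordan block
with a space of polynomials, on which $u_t$ acts by $Q\mapsto Q(\cdot+t)$. Let
$\ell\neq0$ be a $u_t$-invariant linear form on $\R^d$ vanishing on this
block, and let $g(Q)=\mathrm{Id}+Q\otimes\ell$. Then
$u_tg(Q)=g(Q(\cdot+t))u_t$.

Let $t_1\leq\dotsb\leq t_4$, with $\Delta=\max(t_2-t_1,t_4-t_3)\geq1$. By
symmetry, assume that $\Delta=t_4-t_3$. Take
$Q(t)=(t_4-t_1)^{-7}(t_4-t_2)^{-7}\prod_{i\leq3}(t-t_i)^7$. The polynomials
$Q(\cdot+t_i)$ have bounded coefficients for $i\leq3$, while
$Q(t_4)=\Delta^7$. In $\int\prod_if(u_{t_i}x)\dd\mu(x)$, replace $x$ with
$g(rQ)x$ and average over $r\in[0,\Delta^{-7/3}]$. The first three factors
change by $O(\Delta^{-7/3})$. By~\eqref{eq:decay}, the average of the last one
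has $L^2$ norm $O(\Delta^{-7/3+\epsilon})$. So the integral is
$O(\Delta^{-9/4})$, which is integrable in the two outer gaps. The two
remaining variables give a factor $T^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal K$ be the Hilbert space obtained from $\mathcal D$ and the
seminorm $\sigma$. The centralizer of $u_t$ acts continuously and orthogonally
on $\mathcal K$. It contains a copy of $L$, acting on the two blocks of equal
size. It also contains $v_y=\exp(yY_0)$, where $Y_0$ is the upper right corner
matrix of the large block, and $v_y$ commutes with $L$. By~\eqref{eq:decay}
and dominated convergence, $\langle v_yf,f\rangle_{\mathcal K}\to0$ when
$y\to\infty$. We obtain an orthogonal representation of $B\times L$ on
$\mathcal H=L^2(\R,\mathcal K)$, where $(P\phi)(s)=v_{P(s)}\phi(s)$ and
$\beta\phi=\phi\circ\beta^{-1}/\sqrt{\beta'}$.

For a piecewise smooth $\phi:\R\to\mathcal D$ with compact support, let
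\[
 W_T(\phi)(x)=\frac1{\sqrt T}\int\phi(t/T)(u_tx)\dd t.
\]
Then $\norm{W_T(\phi)}_{L^2}\to\norm\phi_{\mathcal H}$. Let $\theta_T$ be the
joint law of these variables for $\phi$ in an orthonormal basis of $\mathcal
H$. The family $\theta_T$ is tight. By Lemma~\ref{lem:L4} and approximation by
step functions, every limit point $\theta$ defines an isometry $W:\mathcal
H\to L^2(\theta)$.

The law $\theta$ is invariant under $L$ and translations, since $\mu$ is
invariant under $L$ and $u_t$. It is also invariant under $V$. Indeed, for
$k\leq11$ there is a matrix $Y_k$ with $(\operatorname{ad}U)^kY_k=k!\,Y_0$.
For $t=O(T)$,
\[
 u_t\exp(cY_k/T^k)=\exp\bigl(c(t/T)^kY_0+O(1/T)\bigr)u_t.
\]
Hence, composition with $\exp(cY_k/T^k)$ changes $W_T(\phi)$ into
$W_T(P\phi)+O(T^{-1/2})$, where $P=cs^k$.

Next, $\theta$ is ergodic for translations. Complete $U$ into an
$\mathfrak{sl}_2$-triple $(U,H,U^-)$. By~\eqref{eq:decay}, the corresponding
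representation on $L^2_0(\mu)$ has a dense set of coefficients in some $L^p$
with $p<\infty$. Therefore, its coefficients between $C^1$ vectors decay
uniformly~\cite{CHH}. The same bounds hold for the conjugate triple
$(TU,H,U^-/T)$. In this basis, $\Ad(u_t)$ has entries polynomial in $t/T$. For
smooth $\phi$, the derivatives of $W_T(\phi)$ along this triple are thus
bounded in $L^2$, after an integration by parts in the terms containing $TU$.
So the correlations under $u_{cT}$ of smooth compactly supported functions of
finitely many $W_T(\phi)$ tend to $0$ when $c\to\infty$, uniformly in $T$.
This proves the claim. The same argument, without conjugation, shows that
$\theta$ is ergodic for $L$.

Let $\mathbb Q$ be a limit point of $(\log T_1)^{-1}\int_1^{T_1}
\delta_{\theta_T}\dd T/T$. Multiplying $T$ by a constant amounts to dilating
$\phi$, so $\mathbb Q$ is invariant under dilations. Let $\nu$ be the
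barycenter of one of its ergodic components. A set which is invariant under
$L$, or under translations, has measure $0$ or $1$ for almost every $\theta$.
Hence, $\nu$ satisfies the assumptions of Theorem~\ref{thm:rigid}.

If the spectrum of $f\in\mathcal K$ for $v_y$ is compact and avoids $0$, then
$\chi\mapsto W(\chi\otimes f)$ is a noise. Such vectors are dense. It follows
that $\chi\mapsto W(\chi\otimes f)$ is a Gaussian white noise under $\nu$ for
every $f$. As white noise is ergodic under translations, the same is true
under almost every $\theta$. We have shown that the distance from $\theta_T$
to the closed set of limit points with this property tends to $0$ in
logarithmic average. So it tends to $0$ along a set $\mathcal T$ of
logarithmic density one. This gives the convergence of finite-dimensional
distributions. Tightness in $C[0,1]$ follows from Lemma~\ref{lem:L4}.
\end{proof}

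\section{Noises}
\label{sec:noises}

A field sends functions with disjoint supports to orthogonal variables. Hence,
a noise satisfies $\norm{n(\chi)}_2=\abs n\norm\chi_2$ for a constant $\abs
n$. With this norm, the noises form a separable Hilbert space $\cN(\Omega)$.
Conditional expectation on a factor is the orthogonal projection on the noises
of this factor. By the spectral theorem, $Pn(\chi)$ is the limit of
$\sum_iv_{P(s_i)}n(\chi1_{J_i})$ along fine partitions into intervals $J_i\ni
s_i$. So the variables $v_yn(\chi)$ generate a factor, which we call the
factor generated by $n$. We write $\nu_\omega$ for the ergodic components of
$\nu$ under $V$.

For a compact interval $I$, let $C_I\subset V^*$ be the set of forms that
vanish on all the multiples of $(s-s_1)(s-s_2)$, for some $s_1,s_2\in I$. It
is a closed symmetric cone containing $\Sigma_I+\Sigma_I$. By B\'ezout's
identity, $C_I\cap C_{I'}=\{0\}$ if $I$ and $I'$ are disjoint. Fix a nonzero
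real Schwartz function $\rho_0$ on $V$ with compactly supported Fourier
transform. The following is a simple case of compensated compactness.

\begin{lem}
\label{lem:cc}
Let $I,I'$ be disjoint compact intervals. Let $g_k,g'_k$ be bounded sequences
in $L^1((1+\abs P)^{-13}\dd P)$, each term having compact spectrum contained
respectively in $C_I$ and $C_{I'}$. If they converge as distributions to
bounded functions $g,g'$, then $\int\rho_0^2g_kg'_k\to\int\rho_0^2gg'$.
\end{lem}
\begin{proof}
The Fourier transforms of $\rho_0g_k$ and $\rho_0g'_k$ converge pointwise and
boundedly. They are supported within a fixed distance of the two cones.
Therefore, the integrand in Parseval's formula is supported in a fixed compact
set.
\end{proof}

In an ergodic $V$-system, let $F_1,F_2\in L^2$ have spectrum in $\Sigma_I$,
and let $F_3,F_4\in L^2$ have spectrum in $\Sigma_{I'}$. Apply the lemma to
$g_k(P)=F_1^2(x\cdot kP)$ and $g'_k(P)=F_3^2(x\cdot kP)$ for a typical $x$.
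The pointwise ergodic theorem shows that $F_1^2F_3^2$ is integrable, and
polarization gives
\begin{equation}
\label{eq:factor}
 \E(F_1F_2F_3F_4)=\E(F_1F_2)\E(F_3F_4).
\end{equation}
For values of fields, this extends by continuity to adjacent intervals.

\begin{lem}
\label{lem:wick}
In an ergodic $B$-system, almost every $\omega$ satisfies
\[
 \int n_1(\chi_1)n_2(\chi_2)\dd\nu_\omega=\langle n_1,n_2\rangle\int\chi_1\chi_2.
\]
In an ergodic $V$-joining of finitely many copies of $\nu_\omega$, any linear
combination $F$ of variables $n(\chi)$ from the different copies satisfies
$\E(F^4)=3\E(F^2)^2$.
\end{lem}
We refer to the last identity, and to its polarized form, as Wick's formula.
It also holds under $\nu$, since the covariances do not depend on $\omega$.
Null sets are first discarded for countable dense families of $n$ and $\chi$,
and $n(\chi)\in L^2(\nu_\omega)$ is then defined by continuity.
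\begin{proof}
Let $q_t(\omega)=\int n(1_{[t,t+1]})^2\dd\nu_\omega$, with $t$ rational. By
orthogonality, a dilation of integer ratio $k$ transforms $q_t$ into the
Birkhoff average $k^{-1}\sum_{i<k}q_{kt+i}$. Letting $k\to\infty$ with $kt$ an
integer, the ergodic theorem in $L^1$ gives $q_t=q_0$. Hence, $q_0$ is
invariant under translations, and then under dilations of integer ratio. It is
constant by ergodicity. This proves the first claim.

Let now $F=Y(\chi)$, where $Y$ is a field on an ergodic $V$-system and $\chi$
is a step function. Write $F=\sum F_i$ by cutting along the dyadic intervals
of generation $k$. Then $F^2=Q_k+2R_k$, with $Q_k=\sum F_i^2$ and
$R_k=\sum_{i<i'}F_iF_{i'}$. The terms of $R_k$ are in $L^2$
by~\eqref{eq:factor}. They are orthogonal: if the intervals are slightly
shrunk, their spectra are disjoint, as four evaluation forms are linearly
independent. Thus $R_k$ converges in $L^2$ to a variable of mean $0$ and
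variance $\E(F^2)^2/2$. So $Q_k$ has a limit $Q$ in $L^1$, and Wick's formula
holds if $Q$ is constant.

For $F=n(1_{[0,1]})$, the above argument with Birkhoff averages shows that $Q$
does not change if $[0,1]$ is replaced with $[2,3]$. Fatou's lemma
and~\eqref{eq:factor} give $\E(Q^2)\leq\E(Q)^2$, so $Q$ is constant. It
follows that $\int n(1_J)^4\dd\nu_\omega=3\abs n^4\abs J^2$. In a joining, and
for step functions, \eqref{eq:factor} now bounds the variance of $Q_k$ by
$\sum\E(F_i^4)$, which tends to $0$. The general case follows by density.
\end{proof}

From now on, we assume that Theorem~\ref{thm:rigid} fails for $\Omega$. In a
self-joining, a prime refers to the second copy. An extension always means an
extension for the action of $B$.

\begin{lem}
\label{lem:tuple}
There are an ergodic extension $\Omega^+$ of $\Omega$ and noises
$\bw=(w_0,\dotsc,w_r)$ on $\Omega^+$, with $0\neq w_0\in\cN(\Omega)$,
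generating a factor $\Omega_1$ with the following properties. For an ergodic
$B$-self-joining of $\Omega_1$, let $z$ be the matrix $z_{ab}=\langle
w'_a-w_a,w_b\rangle$.
\begin{enumerate}
\item There is a linear map $\Lambda$ from matrices to $\cN(\Omega_1)^{r+1}$
such that every such joining satisfies $\abs{\bw'-\bw-\Lambda z}\leq C\abs
z^2$. In particular, $\abs z^2\asymp\abs{\bw'-\bw}^2=-2\tr z$.
\item There is $\epsilon_0>0$ such that every such joining with
$\abs{w'_0-w_0}<\epsilon_0$ is the graph of an automorphism. The corresponding
$\bw'$ form a relatively compact subset of $\cN(\Omega_1)^{r+1}$.
\end{enumerate}
\end{lem}
\begin{proof}
There are a unit vector $\chi_0$, an angle $\vartheta$ and $\delta>0$ such
that, writing $\bar n=n(\chi_0)$, the function
\[
 \Phi(n)=\E\cos(\bar n+\vartheta)-e^{-\abs n^2/2}\cos\vartheta-\delta\abs n^2
\]
takes a positive value on $\cN(\Omega)$. This formula defines $\Phi$ on the
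noises of any ergodic system. The set $\{\Phi\geq0\}$ is bounded. By Wick's
formula, the first four derivatives of $\Phi$ are bounded on bounded sets,
independently of the system. The Hessian is $H_n-\kappa(n)\mathrm{Id}$, where
$\kappa(n)=\Phi(n)+\delta\abs n^2+2\delta$ and
\[
 \langle H_nn_1,n_2\rangle=-\E\bigl(\cos(\bar n+\vartheta)(\bar n_1\bar n_2-\langle n_1,n_2\rangle)\bigr)
 -e^{-\abs n^2/2}\cos\vartheta\,\langle n,n_1\rangle\langle n,n_2\rangle.
\]
By Wick's formula and Bessel's inequality, the Hilbert--Schmidt norm of $H_n$
is bounded by an absolute constant. So $H_n$ has at most $r_0=r_0(\delta)$
eigenvalues of modulus greater than $\delta/2$. If $n$ is a noise of a factor,
then so is $\nabla\Phi(n)$, and $H_n$ commutes with the conditional
expectation on this factor.

Choose $n_0\in\cN(\Omega)$ almost maximizing $\Phi$, so that $\nabla\Phi(n_0)$
is as small as we wish. Choose an ergodic extension $\Omega^+$ in which
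$H_{n_0}$ has the largest possible number of eigenvalues of modulus greater
than $\delta/2$ (compare the sated extensions of~\cite{Austin}). Further
ergodic extensions create no new such eigenvalue. Take $c\in(\delta/2,\delta)$
at distance at least $\delta/(4r_0+4)$ from the moduli of all eigenvalues. Let
$\Pi_n$ be the spectral projection of $H_n$ for the eigenvalues of modulus
greater than $c$. On a ball of fixed radius around $n_0$, it has constant rank
and is of class $C^{1,1}$, with uniform bounds. Consider the equation
\begin{equation}
\label{eq:valley}
 (\mathrm{Id}-\Pi_n)\nabla\Phi(n)=0.
\end{equation}
Near $n_0$, it is equivalent to its projection on $\ker\Pi_{n_0}$. Up to an
error $O(\abs{\nabla\Phi(n_0)})$, its derivative at $n_0$ along this kernel is
$H_{n_0}-\kappa(n_0)\mathrm{Id}$, whose inverse there has norm at most
$1/\delta$. The implicit function theorem, applied in $\cN(\Omega)$, gives a
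solution $w_0\in\cN(\Omega)$ at distance $O(\abs{\nabla\Phi(n_0)})$ from
$n_0$. It is nonzero since $\Phi(w_0)>0$. Let $w_1,\dotsc,w_r$ be an
orthonormal basis of the range $\mathcal R$ of $\Pi_{w_0}$ in $\cN(\Omega^+)$.

Consider an ergodic self-joining of $\Omega_1$. It can be joined ergodically
with $\Omega^+$ over the first copy, so the range of $\Pi_{w_0}$ is still
$\mathcal R$, with the same spectral gap. By the implicit function theorem,
the solutions of~\eqref{eq:valley} near $w_0$ form a $C^{1,1}$ graph over
$\mathcal R$. This also holds in the smaller space $\cN(\Omega_1)$. By
uniqueness, all these solutions $n$ lie in $\cN(\Omega_1)$. So does the range
of $\Pi_n$, since its rank is $r$ in both spaces. Thus the tuples
$(n,n_1,\dotsc,n_r)$, with $n$ such a solution and $\Pi_nn_i=n_i$, form a
fixed $C^{1,1}$ submanifold of $\cN(\Omega_1)^{r+1}$, which is a graph over
$\mathcal R^{r+1}$ near $\bw$.

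If $w'_0$ is close to $w_0$, then $\bw'$ belongs to this manifold, as the
joining is also an extension of the second copy. Exchanging the two copies, we
get~(2). We also get~(1) when $z$ is small, because
$\abs{\bw'-\bw}^2=-2\tr z$. Otherwise, (1) is obvious.
\end{proof}

\begin{lem}
\label{lem:predict}
The variables $v_yw_a(\chi)$ with $\chi$ supported in $(-\infty,0]$ generate
$\Omega_1$. The same holds with $[0,\infty)$.
\end{lem}
\begin{proof}
Let $\mathcal F_t$ be generated by these variables for supports in
$(-\infty,t]$, and let $\mathcal F=\bigcap\mathcal F_t$, which is a factor.
Let $n$ be a linear combination of the $v_yw_a$. Since $\mathcal F_t$ is
$V$-invariant, $\chi\mapsto\E(n(\chi)\mid\mathcal F_t)$ is a field. By affine
invariance, its norm is $c\norm\chi_2$ for $\chi$ supported in $[t,\infty)$,
with $c$ independent of $t$. So this conditional expectation does not change
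when $t$ decreases, and it equals $\E(n(\chi)\mid\mathcal F)$.

Let $n^*=n-\E(n\mid\mathcal F)$. We have shown that $t\mapsto
n^*(1_{[t_0,t]})$ is a martingale. By Wick's formula it is continuous, with
deterministic quadratic variation. By L\'evy's theorem, the $n^*$ are jointly
Gaussian and independent of $\mathcal F$. Suppose that $\bw^*\neq0$, and
adjoin an independent copy $\bw^{**}$ of it. The system stays ergodic, as this
copy is mixing under translations. For small $t\neq0$, the tuple
$\E(\bw\mid\mathcal F)+\cos t\,\bw^*+\sin t\,\bw^{**}$ defines a self-joining
which contradicts Lemma~\ref{lem:tuple}(2). Hence, $\bw$ is $\mathcal
F$-measurable. The other half-line is treated in the same way.
\end{proof}

Let $M$ be the group of automorphisms of $\Omega_1$ commuting with $B$. For
$g\in M$, let $z(g)_{ab}=\langle gw_a-w_a,w_b\rangle$. The next lemma is the
only place where $L$ is used.

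\begin{lem}
\label{lem:lie}
The group $M$ is a Lie group, and $z(\exp\xi)=\dot z(\xi)+O(\abs\xi^2)$ for an
injective linear map $\dot z$. There is $m\in M$ such that $\Ad(m)$ is
unipotent and every $m$-invariant set is invariant under translations.
\end{lem}
\begin{proof}
As $\bw$ generates, the weak topology of $M$ is that of the convergence of
$g\bw$. Lemma~\ref{lem:tuple}(2), applied to $g$ and $g^{-1}$, shows that
$\{g:\abs{gw_0-w_0}\leq\epsilon_0/2\}$ is compact. The entries of
$z(gh)-z(g)-z(h)$ are $\langle hw_a-w_a,g^{-1}w_b-w_b\rangle$, so
\begin{equation}
\label{eq:gleason}
 \abs{z(gh)-z(g)-z(h)}\leq C\abs{z(g)}\abs{z(h)}.
\end{equation}
In particular, $\abs{z(g^2)}\geq\frac32\abs{z(g)}$ near the identity. So $M$
is locally compact without small subgroups, and it is a Lie group by the
Gleason--Yamabe theorem~\cite{Tao}. The same inequalities show that
$2^kz(\exp(2^{-k}\xi))$ converges uniformly near $0$ to a limit $\dot z(\xi)$,
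at distance $O(\abs{z(\exp\xi)}^2)$ from $z(\exp\xi)$. This limit is
continuous and $\dot z(2\xi)=2\dot z(\xi)$, whence $z(\exp\xi)=O(\abs\xi)$. It
is additive by~\eqref{eq:gleason}, and injective since $z(g)\neq0$ for
$g\neq1$.

Call a lift of $\ell\in L$ a $B$-self-joining of $\Omega^+$ which restricts to
the graph of $\ell$ on $\Omega$, and to the graph of some $g\in M$ on
$\Omega_1$. If $\ell$ is close to the identity, any ergodic joining extending
its graph is a lift, by Lemma~\ref{lem:tuple}(2). Lifts can be composed, so
every $\ell$ has one. Hence, the factor $\Omega_0$ of $\Omega$ generated by
all the $\ell w_0$ is also a factor of $\Omega_1$. Moreover, the closed
subgroup of pairs $(g,\ell)\in M\times L$ which agree on $\Omega_0$ projects
onto $L$. The kernel $K$ fixes $w_0$, so it is compact. The ergodic components
of the relatively independent self-joining of $\Omega_1$ over $\Omega_0$ are
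graphs of elements of $K$. Therefore, as in~\cite{Veech}, the $K$-invariant
functions are exactly the functions on $\Omega_0$.

By Levi's theorem, the Lie algebra of $L$ lifts to this group of pairs. The
lifted group centralizes $K$, as it has no nontrivial homomorphism to the
compact group $\mathrm{Aut}(K)^0$. Let $m\in M$ be the exponential of the lift
of a nonzero nilpotent element. Then $\Ad(m)$ is unipotent.

Let $\mathcal J$ be the $\sigma$-algebra of $m$-invariant sets, and $\mathcal
J_0$ its $K$-invariant part. Sets in $\mathcal J_0$ come from $\Omega_0$. They
are $L$-invariant by Moore's theorem, hence invariant under translations. Each
$K$-isotypic component of $L^2(\mathcal J)$ is the space of sections of a
bundle of finite rank over $\mathcal J_0$, on which translations act
fiberwise. The norm of their generator is a finite function on the base, and a
dilation of ratio $2$ multiplies it by $2^{\pm1}$. It vanishes by Poincar\'e
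recurrence.
\end{proof}

\section{Joinings close to the diagonal}
\label{sec:joinings}

We now work on $\Omega_1$ only, and we call it $(\Omega,\nu)$. We realize it
as a compact metric space on which $B$ acts continuously. Let $\nu_\zeta$ be
the ergodic components of $\nu$ for the group generated by $V$ and $m$. They
are invariant under translations by Lemma~\ref{lem:lie}. Note also that the
flow of dilations is ergodic for $\nu$. Indeed, by Mautner's lemma, a function
that it fixes is fixed by translations and by the monomials of positive
degree, hence by $B$.

Let $\mathcal A$ be a countable family made of a dense set of continuous
functions $F$ and of the functions $\abs{n(\chi)-F}^4$, where $n$ and $\chi$
range over countable dense sets containing those that we use below. If a
sequence of joinings converges weakly, and the integrals of $\mathcal A$ for
its marginals converge to those of the limit, then the joint moments of the
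$n(\chi)$ of order at most four converge.

Let $\lambda$ be an ergodic $V$-self-joining of $\nu_\omega$. By orthogonality
and Lemma~\ref{lem:wick}, there are contractions $R(s)$ of $\cN(\Omega)$ such
that
\[
 \int n_1'(\chi_1)n_2(\chi_2)\dd\lambda=\int\chi_1\chi_2\langle R(s)n_1,n_2\rangle\dd s.
\]
Given an integer $N$, the \emph{matrix of $\lambda$} is the bounded function
\[
 z(s,j)_{ab}=\langle R(s)m^jw_a-m^jw_a,m^jw_b\rangle,\qquad0\leq j<N.
\]
Note that $z(\cdot,j)$ is the function $z(\cdot,0)$ of the image of $\lambda$
under $m^j\times m^j$. We write $p(s)^2=N^{-1}\sum_j\abs{z(s,j)}^2$ and
$\norm z_I^2=\int_Ip^2$. In the same way, all norms below include a quadratic
mean over $j$. Constants do not depend on $N$.

\begin{lem}
\label{lem:zoom}
For almost every $\omega$, every $\lambda$ and almost every $s$, there is an
ergodic $B$-self-joining of $\nu$ in which $\langle n'_1,n_2\rangle=\langle
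R(s)n_1,n_2\rangle$ for all $n_1,n_2$. Moreover, $z(s,\cdot)$ is uniformly
within $Cp(s)^2$ of a polynomial in $j$ of degree at most $k_0=\dim M$.
\end{lem}
\begin{proof}
Blow up $\lambda$ at the point $s$ by the factor $e^t$, and average over
$t\in[0,t_1]$. For almost every $(\omega,s)$, the marginals converge to $\nu$
on $\mathcal A$ when $t_1\to\infty$, by Birkhoff's theorem. Suppose that $s$
is a Lebesgue point of the coefficients of $R$. By Wick's formula, a limit is
a $V$-invariant self-joining of $\nu$ such that
\[
 \norm[\Big]{\sum_{i\leq k}n'_1(1_{J_i})n_2(1_{J_i})-\abs J\langle R(s)n_1,n_2\rangle}_2^2
 \leq2\abs{n_1}^2\abs{n_2}^2\abs J^2/k
\]
whenever an interval $J$ is cut into $k$ equal pieces $J_i$. These joinings
form a compact convex set, which is preserved by the affine group. By
amenability, one of them is $B$-invariant. Letting $k\to\infty$ and using
Wick's formula in its ergodic components, we see that almost all of these have
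the required property.

The second claim is obvious unless $p(s)$ is small. In this case some $z(s,j)$
is small, so $R(s)$ is an element $g$ of $M$, and $z(s,j)=z(m^{-j}gm^j)$. Fix
a small ball around $0$ in the Lie algebra. Outside its exponential, $\abs z$
is bounded from below. On each maximal interval of indices for which
$m^{-j}gm^j=\exp\xi_j$ with $\xi_j$ in this ball, $\xi_j$ is a polynomial of
degree at most $k_0$. So its supremum and its quadratic mean on this interval
are comparable. If the interval is not the whole of $[0,N)$, then $\abs{\xi_j}$
is bounded from below at one of its ends. As $p(s)$ is small, there is
therefore a single interval, equal to $[0,N)$, and $\max\abs{\xi_j}\leq
Cp(s)$. The polynomial $\dot z(\xi_j)$ satisfies the claim.
\end{proof}

\begin{prop}
\label{prop:curve}
There is $k$ with the following property. For almost every $\zeta$ and every
interval $I$ whose length is a power of $2$, there are functions
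$\delta_N(\omega)$ tending to $0$ in $\nu_\zeta$-probability such that the
matrix $z$ of any ergodic $V$-self-joining of $\nu_\omega$ satisfies
\begin{equation}
\label{eq:curve}
 \inf_q\norm{z-q}_I\leq o(\norm z_I)+\delta_N(\omega).
\end{equation}
Here $q$ ranges over the polynomials in $(s,j)$ of degree at most $k$, and the
function $o(\cdot)$ depends only on $\zeta$ and $I$.
\end{prop}
\begin{proof}
\emph{Step 1: a linear equation.} Let $I=[0,1]$, and write $z(s)=z(s,0)$. Let
$\gamma>0$ be a small constant, to be chosen in Step~2. By
Lemma~\ref{lem:predict}, there are an interval $J$ and functions
$F_a=w_a(1_J)+e_a$ with $\norm{e_a}_2^2\leq\gamma^2\abs J$, where $F_a$ is a
smooth compactly supported function of finitely many $v_yw_b(1_{J'})$, and the
intervals $J'$ are to the left of $J$, at a positive distance. After a
dilation, all these intervals fit in an interval of length $1/2$. There are
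similar functions with $J'$ to the right of $J$. Take a sequence of such
choices with summable relative errors. For almost every $\zeta$, we select the
first one for which the above bounds hold in $L^2(\nu_\zeta)$.

For a field $Y$ under $\lambda$, write $\E(Y(\chi)^2)=\int\chi^2\abs Y_s^2\dd
s$. For $e\in L^2(\nu_\omega)$, project on the variable $s$ the part of its
spectral measure carried by $\Sigma_\R$. Let $\varrho_e^2$ be the density of
the absolutely continuous part of this projection. Define $k_e(s,s')^2$ in the
same way from the part carried by $\Sigma_J+\Sigma_{J'}$. Both $\varrho_e$ and
$k_e$ have $L^2$ norm at most $\norm e_2$. The Cauchy--Schwarz inequality on
small intervals and~\eqref{eq:factor} give, for $\chi$ supported in $J$ and
$\chi'$ in $J'$,
\begin{equation}
\label{eq:major}
\begin{aligned}
 \abs{\E(eY(\chi))}&\leq\int\abs\chi\varrho_e\abs Y_s\dd s,\\
 \abs{\E(eY(\chi)Y'(\chi'))}&\leq\iint\abs{\chi(s)\chi'(s')}k_e(s,s')\abs Y_s\abs{Y'}_{s'}\dd s\dd s'.
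\end{aligned}
\end{equation}

Let $Z_a=w'_a-w_a$. Write $(\Lambda z)_a=\sum z_{bc}n_{abc}$ and
$Z^0_a(\chi)=\sum n_{abc}(\chi z_{bc})$. By Lemmas~\ref{lem:tuple}
and~\ref{lem:zoom}, $\abs{Z_a-Z_a^0}_s\leq C\abs{z(s)}^2$. Exchanging the
copies transposes $z$. So the same bound holds with a field $Z_a^1$ which is
linear in $z$ and involves the second copy only.

We compute the density on $J$ of $\chi\mapsto\E((F'_a-F_a)w_b(\chi))$ in two
ways. First, since the two marginals of $\lambda$ are equal,
\[
 \E((F'_a-F_a)w_b(\chi))=\int\chi z_{ab}-\E(e'_aZ_b(\chi)).
\]
Here we replace $Z_b$ with $Z^1_b$. Second, by Taylor's formula, $F'_a-F_a$ is
a sum of terms $\partial F_a\cdot v_yZ_c(1_{J'})$ and of a remainder. By
Wick's formula, this remainder has $L^2$ norm at most $C_\zeta\int\abs z^2$,
the integral being over the intervals $J'$. Here we replace $Z_c$ with
$Z_c^0$. In both computations the main terms involve a single copy, so they
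are linear in $z$ with coefficients depending only on $\omega$. These
coefficients and the errors are controlled by~\eqref{eq:major}.

For $s\in[1/2,1]$, we average the resulting identity over all translates of
the left predictors for which $s\in J$. For $s\in[0,1/2]$, we use the right
predictors. We obtain, for almost every $s\in I$,
\begin{multline}
\label{eq:linear}
 \abs*{z(s)-\mathsf A_\omega(s)z(s)-\int_I\mathsf K_\omega(s,s')z(s')\dd s'}\\
 \leq\varrho_\omega(s)\abs{z(s)}^2+\int_Ik_\omega(s,s')\abs{z(s')}^2\dd s'+\mathsf e(s),
\end{multline}
where $\abs{\mathsf A_\omega}\leq\varrho_\omega$, $\abs{\mathsf K_\omega}\leq
k_\omega$ and $\norm{\mathsf e}_2\leq C_\zeta\int_I\abs z^2$. Only $z$ and
$\mathsf e$ depend on $\lambda$. Since $\nu_\zeta$ is invariant under
translations, $\int\norm{k_\omega}_2^2\dd\nu_\zeta<\infty$ and
\begin{equation}
\label{eq:small}
 \int\varrho_\omega(s)^2\dd\nu_\zeta\leq C\gamma^2\quad\text{for almost every }s\in I,
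\end{equation}
with $C$ independent of $\gamma$ and $\zeta$.

\emph{Step 2: averaging along $m$.} Write~\eqref{eq:linear} for each
$z(\cdot,j)$, with coefficients taken at $\omega m^j$. Project it orthogonally
on the polynomials in $j$ of degree at most $k_0$. This projection is bounded
from normalized $\ell^1$ to $\ell^\infty$, uniformly in $N$. Let $q(s,\cdot)$
be the projection of $z(s,\cdot)$. By Lemma~\ref{lem:zoom},
$\max_j\abs{z-q}\leq Cp^2$. Also $\abs q\geq cp^2$, as the mean of $-\tr z$ is
comparable to $p^2$. Hence, $\abs q\asymp p$.

Denote averages under $\nu_\zeta$ with a bar. By the mean ergodic theorem, the
functions $N^{-1}\sum_j(j/N)^i(\mathsf A_{\omega m^j}-\bar{\mathsf A})$ with
$i\leq2k_0$ tend to $0$ in $L^2(I)$, in $\nu_\zeta$-probability. The same
holds for $\mathsf K$, $\varrho$ and $k$. As $z$ is bounded, we get
\begin{equation}
\label{eq:averaged}
 \abs{q-\bar{\mathsf A}q-\bar{\mathsf K}q}(s)\leq C\gamma p(s)^2+C\int_I\bar k(s,s')p(s')^2\dd s'+\mathsf e(s),
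\end{equation}
now with $\norm{\mathsf e}_2\leq C_\zeta\norm z_I^2+\delta_N(\omega)$.
By~\eqref{eq:small}, $\abs{\bar{\mathsf A}}\leq C\gamma$. We choose $\gamma$
small enough to absorb the terms containing it. This gives $p\leq
p_1+C\mathsf e$, where $p_1(s)=C\norm{\bar k(s,\cdot)}_2\norm z_I$. As $p$ is
bounded, $p^2\leq C\min(p_1,p_1^2)+C\mathsf e$. By dominated convergence,
$\norm{p^2}_2\leq o(\norm z_I)+C\delta_N$. The right-hand side
of~\eqref{eq:averaged} thus satisfies a bound of the same form.

The operator $\mathrm{Id}-\bar{\mathsf A}-\bar{\mathsf K}$ is Fredholm on
$L^2(I)$. Let $\cZ_1$ be the finite-dimensional space spanned by the entries
of the elements of its kernel. It depends measurably on $\zeta$. We have
proved~\eqref{eq:curve}, with $q$ polynomial in $j$ and with entries in
$\cZ_1$ as a function of $s$.

\emph{Step 3: only polynomials occur.} Transport this result by affine maps.
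For almost every $\zeta$, we get a space $\cZ_\ell\subset L^2(0,\ell)$ for
which the estimate holds on every interval of length $\ell$. This applies to
all powers of $2$ and to almost all $\ell$; call these lengths admissible. Let
$\cZ$ be the space of functions on $I$ whose restriction to every subinterval
of admissible length $\ell$ belongs to $\cZ_\ell$. It is cut out of $\cZ_{\abs
I}$ by finitely many of these conditions. Hence, the estimate holds with
$\cZ$.

Let $g\in\cZ$, and let $\ell<\abs I$ be admissible. The restrictions of the
translates of $g$ span a subspace of $\cZ_\ell$ which is stable under
differentiation. So $g$ solves a linear differential equation with constant
coefficients, of order at most $\dim\cZ_\ell$, and each of its exponents $\xi$
satisfies $e^{\xi s}\in\cZ_\ell\otimes\mathbb C$. Choose $k'$ such that
$\dim\cZ_1\leq k'$ with positive probability. As dilations are ergodic, almost
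every $\zeta$ has arbitrarily small admissible $\ell$ with $\dim\cZ_\ell\leq
k'$. So the order is at most $k'$.

Finally, consider the $\xi$ such that $e^{\xi s}\in\cZ_{2^{-i}}\otimes\mathbb
C$ for all large $i$. They form a finite set, since
$\liminf\dim\cZ_{2^{-i}}<\infty$ by recurrence. A dilation of ratio $2$
multiplies this set by $2^{\pm1}$. By recurrence again, it is contained in
$\{0\}$. Thus $g$ is a polynomial of degree less than $k'$.
\end{proof}

We will need this result for families of joinings indexed by curves. A
\emph{profile} of $\omega$ is a measurable function $z(s,y,y',j)$ such that,
for almost every $P\in V$, the function $z_P(s,j)=z(s,P(s),P'(s),j)$ is the
matrix of an ergodic $V$-self-joining of $\nu_\omega$. For a bounded set
$O\subset\R^3$ of positive volume, let $\norm z_O$ be the quadratic mean of
$z$ on $O$.

\begin{prop}
\label{prop:profile}
There is $k$ with the following property. Consider a typical $\zeta$, nonempty
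bounded open sets $O\subset O'\subset\R^3$, and $\varsigma>0$. For every small
enough $\epsilon$, with $\nu_\zeta$-probability tending to $1$ when
$N\to\infty$, every profile of $\omega$ with $\norm z_O\leq\epsilon$ satisfies
$\norm{z-q}_{O'}\leq\varsigma\epsilon$ for some polynomial $q(s,y,y',j)$ of
degree at most $k$.
\end{prop}
\begin{proof}
We use Proposition~\ref{prop:curve} for the countably many intervals with
rational endpoints to which it applies. We may require that
$\delta_N\leq\epsilon^2$ for the first $\lfloor1/\epsilon\rfloor$ of them. It
is therefore enough to consider a sequence of profiles along which
$\epsilon\to0$ and $\delta_N=o(\epsilon)$ for each interval. Take such an
interval $I$ containing the projection of $O'$. Equip $V$ with the image of a
fixed nondegenerate centered Gaussian measure under the affine map from
$[0,1]$ to $I$. Let $\norm z^2=\E\norm{z_P}_I^2$.

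Let us show that $\norm z\to0$. If the matrix of a joining tends to $0$ on an
interval, then it is small on any slight translate of this interval, being
bounded. By~\eqref{eq:curve} and the equivalence of norms on polynomials, it
tends to $0$ on this translate. The admissible size of the translation depends
only on the length and on $\zeta$. Iterating, we see that the matrix tends to
$0$ on $I$. So $\norm{z_P}_I\to0$ locally in measure on the open set of those
$P$ whose curve of jets $(s,P(s),P'(s))$ meets $O$. By Hermite interpolation,
every point of $I\times\R^2$ lies on such a curve. Hence, $z\to0$ locally in
measure, and $\norm z\to0$.

Let $r(s,s')$ be the maximal correlation between the Gaussian vectors
$(P(s),P'(s))$ and $(P(s'),P'(s'))$. Off the diagonal, it is continuous and
less than $1$. We use two standard facts~\cite{Janson} about functions
$F_1,F_2$ of these two vectors. One has
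$\E\abs{F_1F_2}\leq\norm{F_1}_{1+r}\norm{F_2}_{1+r}$, by hypercontractivity.
If $F_1,F_2$ only have Hermite components of degree greater than $k_1$, then
$\abs{\E(F_1F_2)}\leq r^{k_1}\norm{F_1}_2\norm{F_2}_2$.

Expand $\E\norm{z_P}_I^4$ as an integral over $(s,s')$. The region
$\abs{s-s'}\leq t$ contributes at most $Ct\norm z^2$. By the first fact and
the boundedness of $z$, the rest contributes at most $C\norm z^{4/(1+r_t)}$
for some $r_t<1$. So $\E\norm{z_P}_I^4=o(\norm z^2)$. The $P$ for which
$\norm{z_P}_I$ is not small are thus negligible, and we can
integrate~\eqref{eq:curve}. It follows that $z$ is within $o(\norm
z+\epsilon)$ of a function which is polynomial in $(s,j)$.

Let $\Pi$ be the orthogonal projection on these functions. It commutes with
the Hermite decomposition. Let $z^>$ be the part of $z$ of Hermite degree
greater than $k_1$. By the second fact,
\[
 \norm{\Pi z^>}^2\leq\frac C{\abs I}\iint r(s,s')^{k_1}\norm{z^>(s)}_2\norm{z^>(s')}_2\dd s\dd s'
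 \leq\frac14\norm{z^>}^2
\]
for a large $k_1$, which does not depend on $I$ or $\zeta$. So
$\norm{z^>}\leq2\norm{z-\Pi z}$. We conclude that $z$ is within $o(\norm
z+\epsilon)$ of a polynomial in $(s,P,j)$ of bounded degree.

For each $j$, it also belongs to the closed subspace of functions of
$(s,P(s),P'(s))$. A closed subspace and a finite-dimensional one make a
positive angle, modulo their intersection. Here, the intersection consists of
polynomials in $(s,y,y')$ of bounded degree, as one sees by restricting to
affine $P$. Hence, $\norm{z-q}=o(\norm z+\epsilon)$ for a polynomial
$q(s,y,y',j)$ of bounded degree. To conclude, note that $\norm\cdot_O$ and
$\norm\cdot_{O'}$ are dominated by $\norm\cdot$, and that all three are
equivalent on these polynomials. This gives $\norm z=O(\epsilon)$, and then
$\norm{z-q}_{O'}=o(\epsilon)$.
\end{proof}

\section{Counting orbits}
\label{sec:counting}

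By Minlos' theorem, a noise $n$ defines a random tempered distribution $n_x$
on $\R^2$, with frequencies in $E$ in the variable $y$, such that
\[
 \int n_x(s,P(s))\chi(s)\dd s=n(\chi)(xP)
\]
for smooth compactly supported $\chi$. Fix a real even Schwartz function
$\varphi$ with $\hat\varphi$ compactly supported and $\hat\varphi(0)=1$. Let
$\varphi_A(s)=A\varphi(As)$. We define pseudo-distances on $\Omega$ by
\[
 d_{X,A}(x,x')^2=\frac1N\sum_{n}\frac1{4X^2A^2}
 \int_{\abs s\leq X,\ \abs y\leq XA}\abs{\varphi_A*(n_x-n_{x'})}^2\dd s\dd y,
\]
where $n$ ranges over the $m^jw_a$ with $j<N$, and the convolution is in $s$.
A dilation of ratio $c$ transforms $d_{X,A}$ into $d_{cX,A/c}$. So multiplying
$X$ or $A$ by the same factor should reveal the same amount of information on
$x$. We will see that four sheared copies of the first operation reveal as
much as five iterations of the second one.

Let $P_1,\dotsc,P_4$ be the polynomials $\pm s^{11}\pm(s-1)^{11}$. Let $X$ be
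a large number. To a triple $\bx=(X_1,A_1,P)$ we associate the box
\[
 \{(s,y,y'):\abs s\leq X_1,\ \abs{y-P(s)}\leq X_1A_1,\ \abs{y'-P'(s)}\leq A_1\},
\]
which we also denote by $\bx$, and the sequence of pseudo-distances
\[
 d^l_\bx(x,x')=d_{X_1,A_1X^l}(x\cdot X^lP,\ x'\cdot X^lP),\qquad l\geq0.
\]
We write $c\bx$ for the box whose three bounds are multiplied by $c$. The only
boxes that we use are
\[
 (1,1,0),\quad(1,X,0),\quad(1,X^5,0),\quad(3,1,0),\quad(3,1,P_i),\quad(X,1,P_i).
\]
The next lemma is a variant of Bernstein's cross theorem. It is the reason for
the degree $11$.

\begin{lem}
\label{lem:hull}
A polynomial $q(s,y,y')$ of degree at most $k$ which is bounded by $1$ on the
four boxes $(X,1,P_i)$ is bounded by $C_k$ on the box $(1,X^5,0)$.
\end{lem}
\begin{proof}
Write $(y,y')=t_1(s,11)+t_2(s-1,11)$. This change of variables has a constant
determinant, so its inverse is polynomial. Let $S_1=s^{10}$ and
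$S_2=(s-1)^{10}$. The points with $s\in[X/2,X]$, $\abs{t_1\pm S_1}\leq1$ and
$\abs{t_2\pm S_2}\leq1$ lie in bounded dilates of the four boxes. So $q$ is
bounded there.

Let $N_{2i}(t,S)=(t^2-S^2)^i$ and $N_{2i+1}=tN_{2i}$. Suppose that a
polynomial $\sum c_iN_i(t,S)$ of bounded degree is bounded for $\abs{t\pm
S}\leq1$. Then so are its even and odd parts. Since $t^2-S^2$ covers $[-S,S]$,
we get $c_i=O(S^{-i/2})$. Now expand
\[
 q=\sum c_{i_1i_2}(s)N_{i_1}(t_1,S_1)N_{i_2}(t_2,S_2).
\]
We find $c_{i_1i_2}=O(X^{-5(i_1+i_2)})$ on $[X/2,X]$. As the $N_i$ are monic,
these coefficients are polynomials of bounded degree. So the same bound holds
on $[-1,1]$. On the box $(1,X^5,0)$, we have $t_1,t_2=O(X^5)$, and therefore
$N_i=O(X^{5i})$.
\end{proof}

We now relate the distances to the profiles.

\begin{lem}
\label{lem:limit}
Fix $X$, $N$, $\delta>0$ and a typical $\omega$. There is a set $\cG$ with
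$\nu_\omega(\cG)>1-\delta$, totally bounded for each $d^l_\bx$, with the
following property. Consider finitely many sequences $x^\alpha_l\in\cG$,
defined for infinitely many $l$. Along a subsequence, there are profiles
$z^{\alpha\beta}$ of $\omega$ such that
\begin{gather}
\label{eq:compare}
 C^{-1}\norm{z^{\alpha\beta}}_{\bx/C}\leq\lim d^l_\bx(x_l^\alpha,x_l^\beta)\leq C\norm{z^{\alpha\beta}}_{C\bx},\\
\label{eq:add}
 \abs{z^{\alpha\beta}-z^{1\beta}+z^{1\alpha}}\leq C(\abs{z^{1\alpha}}^2+\abs{z^{1\beta}}^2).
\end{gather}
The constant $C$ does not depend on $X$, $N$, $\delta$ or $\omega$.
\end{lem}
\begin{proof}
Let $h=X^{-l}$. For a noise $n$, let $U_h(s,y)=h^{1/2}n_x(s,y/h)$. The random
function $(1+h\partial_s)^{-1}U_h$ has covariance $O(e^{-\abs{s-s'}/h})$. By
Wick's formula,
\begin{equation}
\label{eq:weighted}
 \int(1+s^2+y^2)^{-2}\abs{(1+h\partial_s)^{-1}U_h}^2\dd s\dd y
\end{equation}
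has bounded mean and variance $O(h)$. So it is almost surely bounded in $l$.
The same holds at the points $x\cdot X^lP_i$. We choose $\cG$ on which these
bounds are uniform for $n=m^jw_a$. By the ergodic theorem and Egorov's
theorem, we can also ensure that the averages of each function of $\mathcal A$
over the large dilates of each rational cube of $V$ converge uniformly on
$\cG$. As the pseudo-distances are separable, a further small reduction makes
$\cG$ totally bounded for all of them.

Consider the image of Lebesgue measure under
$P\mapsto(P,(x^\alpha_l\cdot X^lP)_\alpha)$. Along a subsequence, it converges
to a measure $\dd P\,\lambda_P$, where $\lambda_P$ is a $V$-invariant joining
of copies of $\nu_\omega$. Let $Y$ be a linear combination of the noises
$m^jw_a$ of the different copies. In each ergodic component of $\lambda_P$, it
has a bounded density $\abs Y_s^2$. Let $c(s,P)$ be its average over the
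components.

We claim that this density does not depend on the component. Let $\chi,\chi'$
be supported in disjoint compact intervals. Apply Lemma~\ref{lem:cc} to the
values of $Y(\chi)^2$ and $Y(\chi')^2$ at $(x_l^\alpha\cdot X^lP)_\alpha$, and
use~\eqref{eq:factor} in each component. We get
\[
 \int\rho_0(P)^2\operatorname{Cov}_{\lambda_P}(\abs Y_s^2,\abs Y_{s'}^2)\dd P=0
\]
for almost every $(s,s')$. Integrating over $J\times J$, we see that
$\int_J\abs Y_s^2\dd s$ has zero variance for almost every $P$. This proves
the claim. By polarization, almost all components have the same matrices
$z^{\alpha\beta}(s,P,j)$. They satisfy~\eqref{eq:add}, since for $j=0$ the
entries of its left-hand side are the inner products at $s$ of
$w_a^\beta-w_a^\alpha$ and $w_b^\alpha-w_b^1$, and likewise for other $j$.

Let now $U_h$ be the linear combination of rescaled distributions that
corresponds to $Y$. By~\eqref{eq:weighted}, it has along a subsequence a
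semiclassical defect measure $\mathfrak m$, in the variables $(s,y)$ and the
dual variables $(\xi,\eta)$, see~\cite[Chapter~5]{Zworski}. This measure is
carried by $\eta\in E$. For $\rho\in C_c^\infty(V)$, let $\rho_{s,t}$ be the
density of the image of $\rho\dd P$ under
$P\mapsto(P(s),(P(s+t)-P(s))/t)$. It is smooth in all variables, including at
$t=0$. We have
\[
 \int\rho(P)\,Y(\chi)^2\bigl((x_l^\alpha\cdot X^lP)_\alpha\bigr)\dd P=\langle\mathsf T_hU_h,U_h\rangle,
\]
where
\[
 \mathsf T_hU(s,y)=h^{-1}\iint\chi(s)\chi(s+t)\rho_{s,t}(y,y')\,U(s+t,y+ty')\dd t\dd y'.
\]
The symbol of this operator is obtained by replacing the last factor with
$e^{it(\xi+y'\eta)/h}$. Cut it off smoothly to a neighborhood of $\eta\in E$.
By Fourier inversion, it then converges in the Schwartz space, and its limit
for $\eta\in E$ is $2\pi\abs\eta^{-1}\chi(s)^2\rho_{s,0}(y,-\xi/\eta)$. Let
$\mathfrak m'$ be the image of $2\pi\abs\eta^{-1}\mathfrak m$ under
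$y'=-\xi/\eta$. We obtain
\[
 \iint\rho(P)\chi(s)^2c(s,P)\dd s\dd P=\int\chi(s)^2\rho_{s,0}(y,y')\dd\mathfrak m'.
\]
Thus $c$ is the pullback of $\mathfrak m'$ under the submersion
$(s,P)\mapsto(s,P(s),P'(s))$. In other words, $c$ is a function of the jet,
and this function is the density of $\mathfrak m'$. By polarization, the
$z^{\alpha\beta}$ are profiles.

Finally, take for $Y$ the difference of the copies $\alpha$ and $\beta$ of
$m^jw_a$. Sum over $a$ and average over $j$. The density of $\mathfrak m'$
becomes the mean of $-2\tr z^{\alpha\beta}\asymp\abs{z^{\alpha\beta}}^2$. For
$\bx=(X_1,A_1,0)$, the square of $d^l_\bx(x_l^\alpha,x_l^\beta)$ tends to
\[
 \frac1{4X_1^2A_1^2}\int_{\abs s\leq X_1,\ \abs y\leq X_1A_1}\abs{\hat\varphi(\xi/A_1)}^2\dd\mathfrak m.
\]
As $\abs\eta\asymp1$, this gives~\eqref{eq:compare}. For the sheared boxes, we
apply the same argument to the points $x_l^\alpha\cdot X^lP_i$, whose limit
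joinings are $\lambda_{P+P_i}$.
\end{proof}

Given $\epsilon>0$, choose a maximal $\epsilon$-separated subset of $\cG$ for
$d^l_{(1,1,0)}$, and assign each point of $\cG$ to a nearest element of this
subset. Adding the complement of $\cG$ as an extra atom, we get a finite
partition $\cP_l$. Define $\cQ_l^i$ in the same way from $d^l_{(X,1,P_i)}$.

\begin{lem}
\label{lem:partitions}
There is a constant $C_0$, and for each $\tau\geq1$ a constant $C_\tau$, with
the following property. Fix $X,\delta,\tau$, a typical $\zeta$, and a small
enough $\epsilon$. With $\nu_\zeta$-probability tending to $1$ when
$N\to\infty$, the following assertions hold for all large $l$.
\begin{enumerate}
\item Each atom of $\cP_l$ in $\cG$ has diameter at most $C_0\epsilon$ for
$d^l_{(3,1,0)}$ and $d^l_{(3,1,P_i)}$.
\item Each atom of $\cP_l$ meets at most $X^{C_0}$ atoms of $\cP_{l+1}$ or of
$\cQ_l^i$.
\item Each atom of $\cP_{l+1}$ or of $\cQ^i_l$ meets at most $C_0$ atoms of
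$\cP_l$.
\item Each atom of $\bigvee_i\cQ_l^i$ meets at most $C_0$ atoms of
$\cP_{l+5}$.
\item Each ball of radius $\tau\epsilon$ for $d^l_{(X,1,P_i)}$ meets at most
$C_\tau$ atoms of $\cQ_l^i$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that one assertion fails for infinitely many $l$. This is witnessed by
a bounded number of sequences $x_l^\alpha\in\cG$, namely centers of atoms and
points in their intersections. Any two of them are linked by a bounded number
of steps, each of length $O(\tau\epsilon)$ for one of our boxes. Apply
Lemma~\ref{lem:limit}, and take a bounded open set $O'$ containing all the
$C\bx$. By Proposition~\ref{prop:profile}, a profile which is $O(\epsilon)$ on
one box $\bx/C$ is $O_X(\epsilon)$ on $O'$. By the triangle inequality, all
the $z^{\alpha\beta}$ are $O_{X,\tau}(\epsilon)$ on $O'$.

By the same proposition, $z^{1\alpha}=q^\alpha+o(\epsilon)$ in $L^2(O')$, for
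a polynomial $q^\alpha$ of size $O_{X,\tau}(\epsilon)$. As profiles are
bounded, it follows that $\abs{z^{1\alpha}}^2=o(\epsilon)$ in $L^2(O')$. So
$z^{\alpha\beta}=q^\beta-q^\alpha+o(\epsilon)$ by~\eqref{eq:add}. Up to an
error $o(\epsilon)$, \eqref{eq:compare} now shows that $\lim
d_\bx^l(x_l^\alpha,x_l^\beta)$ is comparable to
$\sup_\bx\abs{q^\alpha-q^\beta}$, with constants independent of $X$ and $N$.

These suprema are norms on a space of polynomials of bounded dimension. The
norm for $(1,1,0)$ is comparable to those for $(3,1,0)$ and $(3,1,P_i)$. It is
dominated by the other ones, and it dominates them up to a factor $X^C$. By
Lemma~\ref{lem:hull}, the norm for $(1,X^5,0)$ is dominated by the maximum of
the norms for the boxes $(X,1,P_i)$. Finally, in a normed space of dimension
$D$, a ball of radius $R$ contains at most $(1+2R)^D$ points which are
$1$-separated. For suitable $C_0$ and $C_\tau$, these facts exclude each of
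the five failures.
\end{proof}

The partitions depend on $\cG$, so they are not equivariant under dilations.
We compare them with the equivariant quantity
\[
 J_{X,A}(x)=-\log\nu_{\omega(x)}\Bigl\{x':\sup_{X'\leq X}d_{X',A}(x,x')\leq\tau\epsilon\Bigr\}.
\]
It is nondecreasing in $X$, and its law under $\nu$ depends only on the
product $XA$.

\begin{lem}
\label{lem:maximal}
Outside a set of $\nu$-measure at most $C(C_0/\tau)^2$, where $C$ is absolute,
one has
\[
 J_{1,A}(x)\leq\log2-\log\nu_{\omega(x)}\{x':d_{3,A}(x,x')\leq C_0\epsilon\}.
\]
\end{lem}
\begin{proof}
Let $g$ be a uniformly distributed translation of the plane in
$[-1,1]\times[-A,A]$. Fix $x$, and let $S=\{x':d_{2,A}(x,x')\leq\frac32
C_0\epsilon\}$. The ball around $xg$ that appears in the statement is
contained in $Sg$. The numbers $d_{X',A}(xg,x'g)^2$ are the averages of a
single function over homothetic rectangles centered at $g$. For $x'\in S$, the
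Hardy--Littlewood inequality shows that $\sup_{X'\leq1}d_{X',A}(xg,x'g)
>\tau\epsilon$ with probability at most $C(C_0/\tau)^2$. By Markov's
inequality, $J_{1,A}(xg)\leq\log2-\log\nu_{\omega(x)}(S)$ except with twice
this probability. We conclude by integrating over $x$, since $xg$ has law
$\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $\delta=1/(300(C_0+1))$. Choose $\tau$ so that the exceptional set of
Lemma~\ref{lem:maximal} has measure at most $\delta$. For $A=X^l$, let
$\pi_l(\omega)$ be its $\nu_\omega$-measure. Below, $C'$ denotes constants
depending only on $C_0$, $C_\tau$ and $\delta$. We will choose $X$, then
$\epsilon$, then $N$, and finally let an integer $l_1$ tend to infinity.

Let $\Theta=(C_0+1)l_1\log X$ and
$\Delta_l=\min(J_{X,X^l},\Theta)-\min(J_{1,X^l},\Theta)\geq0$. Define
\[
 \Psi(\omega)=\int\Bigl(\sum_{l<l_1}\Delta_l-\min(J_{1,X^{l_1}},\Theta)\Bigr)\dd\nu_\omega
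 +C_0\log X\sum_{l<l_1}\pi_l(\omega)+\Theta\pi_{l_1}(\omega).
\]
As $J_{X,X^l}$ and $J_{1,X^{l+1}}$ have the same law, the first sum telescopes
in expectation. Hence,
\begin{equation}
\label{eq:upper}
 \int\Psi\dd\nu\leq2\delta\Theta,\qquad\Psi\geq-\Theta.
\end{equation}

Consider now $\omega$ satisfying the conclusion of Lemma~\ref{lem:partitions}
for $l\geq l_0$. Entropies $H$ and information functions
$I_\cP(x)=-\log\nu_\omega(\cP(x))$ refer to $\nu_\omega$. Terms $O(1)$ are
bounded when $l_1\to\infty$. Fix $i$ and $l_0\leq l<l_1$. Write $\cP=\cP_l$,
$\cQ=\cQ^i_l$ and $\tilde x=x\cdot X^lP_i$. The map $x\mapsto\tilde x$
preserves $\nu_\omega$. We make three observations.
\begin{itemize}
\item By~(1) and Lemma~\ref{lem:maximal}, $J_{1,X^l}(\tilde x)\leq
I_\cP(x)+\log2$ outside a set of measure $\pi_l+\delta$.
\item By~(5) and Fubini's theorem, $\int\exp(I_\cQ(x)-J_{X,X^l}(\tilde
x))\dd\nu_\omega\leq C_\tau$. So $J_{X,X^l}(\tilde x)\geq I_\cQ(x)-C'$ outside
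a set of measure $\delta$.
\item By~(2), $\cQ$ has $O(X^{C_0l_1})$ atoms. So $I_\cQ\leq\Theta$ outside a
set of measure $\delta$, if $l_1$ is large.
\end{itemize}
Thus $I_\cQ(x)-I_\cP(x)\leq\Delta_l(\tilde x)+C'$ outside a set of measure
$\pi_l+3\delta$. There, we write $I_{\cQ|\cP}=I_\cQ-I_\cP+I_{\cP|\cQ}$, and
the last term has integral at most $\log C_0$ by~(3). By~(2), the integral of
$I_{\cQ|\cP}$ over the exceptional set is at most
$(\pi_l+3\delta)C_0\log X+1$. This gives
\[
 H(\cQ^i_l\mid\cP_l)\leq\int\Delta_l\dd\nu_\omega+(\pi_l+3\delta)C_0\log X+C'.
\]
By~(4), $H(\cP_{l+5})-H(\cP_l)\leq\sum_{i=1}^4H(\cQ_l^i\mid\cP_l)+\log C_0$.
We sum over $l$, and use~(3) to bound the last terms from below. We find
\[
 \frac54H(\cP_{l_1})\leq\sum_{l<l_1}\Bigl(\int\Delta_l\dd\nu_\omega+\pi_lC_0\log X\Bigr)
 +3\delta\Theta+C'l_1+O(1).
\]
On the other hand, (1) and Lemma~\ref{lem:maximal} give
\[
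 \int\min(J_{1,X^{l_1}},\Theta)\dd\nu_\omega\leq H(\cP_{l_1})+\log2+(\pi_{l_1}+\delta)\Theta.
\]
Therefore,
\begin{equation}
\label{eq:lower}
 \Psi(\omega)\geq\frac14H(\cP_{l_1})-4\delta\Theta-C'l_1-O(1).
\end{equation}

It remains to see that the entropy grows. Under $\nu_\omega\otimes\nu_\omega$,
the variable $d_{1,A}^2$ has mean $2\abs\bw^2\norm\varphi_2^2>0$. Its variance
is $O(1/A)$ by Wick's formula. If $\epsilon$ is small, each atom of
$\cP_{l_1}$ in $\cG$ thus has measure $O(X^{-l_1/2})$. It follows that
$H(\cP_{l_1})\geq\frac13l_1\log X-O(1)=100\delta\Theta-O(1)$. We choose $X$
with $C'\leq\delta\log X$. Then~\eqref{eq:lower} gives
\begin{equation}
\label{eq:final}
 \liminf_{l_1\to\infty}\Psi(\omega)/\Theta\geq20\delta.
\end{equation}

The set of $\omega$ satisfying~\eqref{eq:final} is measurable, as $\Psi$
involves neither $\cG$ nor the partitions. For almost every $\zeta$ and every
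small enough $\epsilon$, its $\nu_\zeta$-measure tends to $1$ when
$N\to\infty$. We can therefore choose $\epsilon$, and then $N$, so that its
$\nu$-measure is at least $1-\delta$. Fatou's lemma and~\eqref{eq:upper} give
$20\delta(1-\delta)-\delta\leq2\delta$, a contradiction.
\end{proof}

Let us indicate what remains open. We do not know whether the convergence in
Theorem~\ref{thm:main} holds along all times. The logarithmic average is what
provides the invariance under dilations, which is essential in our proof. The
size $22$ is only needed for Lemma~\ref{lem:L4}, and we have not tried to
optimize it. The two equal blocks provide the group $L$, which makes the
bound~\eqref{eq:small} uniform in $s$. In particular, our argument does not
cover the regular unipotent flow.

\end{document}
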